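\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

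\title{Symplectic capacities\\ and log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach a star-shaped domain in $\bC^n$ to every ideal supported at the origin, and compute all of its Gutt--Hutchings capacities in terms of valuations. The capacities obey a Weyl law, whose constant is the inverse of the log canonical threshold. No symmetry of the ideal is required. Monomial ideals recover the formula of Gutt and Hutchings for concave toric domains, and invariant ideals on spaces of matrices give closed formulas for the Schatten balls of exponent at most two.
\end{abstract}

\section{Introduction}

The higher capacities of Ekeland and Hofer \cite{EH} were first computed for ellipsoids and polydiscs. Their Floer-theoretic counterparts $c_1\le c_2\le\cdots$ have been computed for convex and concave toric domains by Gutt and Hutchings \cite{GH}, and there are related results for monotone toric domains in dimension four \cite{Liang}. A basic open problem, which goes back to \cite{CHLS}, asks which domains satisfy a \emph{Weyl law}, in the sense that $c_k/k$ converges, and what the limit measures. The answer is known for convex and concave toric domains \cite{GH}. Irie \cite{Irie} treated all star-shaped toric domains in dimension four, assuming a conjectural chain model. Li and Zhang \cite{LZ} have recently treated all toric domains, for sheaf-theoretic capacities which are expected to agree with $c_k$.

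These results depend on an action of an $n$-dimensional torus. We solve the problem, and find every $c_k$, for a class of domains defined without a group action. Let $n\ge2$, and let $\fa=(f_1,\dots,f_l)\subset\bC[z_1,\dots,z_n]$ be an ideal whose zero set is the origin. The function
\begin{equation}\label{eq:phi}
 \varphi=\log\bigl(|f_1|^2+\dots+|f_l|^2\bigr)+|z|^2
\end{equation}
defines a Liouville form $d^c\varphi$ on a punctured neighborhood of the origin. We will identify this neighborhood with an outer collar of a compact star-shaped domain $X_\fa$ in the standard symplectic $\bC^n$. Thus $X_\fa$ is the domain that one removes in order to blow up $\fa$ symplectically. It is a ball if $\fa$ is the maximal ideal, and a concave toric domain if the $f_j$ are monomials.

\begin{theorem}\label{th:main}
For every $k\ge1$, one has
\begin{equation}\label{eq:main}
 c_k(X_\fa)=\max\{v(\fa)\mid A(v)\le k+n-1\}.
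\end{equation}
In particular,
\begin{equation}\label{eq:weyl}
 c_k(X_\fa)=\frac{k}{\lct(\fa)}+O(1)\qquad(k\to\infty).
\end{equation}
\end{theorem}

Here $v$ runs over the \emph{divisorial valuations} $v=q\ord_F$, where $q$ is a positive integer and $F$ is a prime divisor over the origin on a smooth birational model $Y$ of $\bC^n$. The \emph{log discrepancy} is $A(v)=q(1+\ord_FK_{Y/\bC^n})$, and the \emph{log canonical threshold} is $\lct(\fa)=\min_vA(v)/v(\fa)$.

The domains $X_\fa$ approximate some classical bodies after rescaling. Let $p\le q$, and write $\sigma_1,\dots,\sigma_p$ for the singular values of a matrix $Z\in\bC^{p\times q}$. Let $G:\bR_{\ge0}^p\to\bR$ be continuous, concave, symmetric, homogeneous of degree one, and positive away from the origin. Put
\[
 X_G=\{Z\mid G(\pi\sigma_1^2,\dots,\pi\sigma_p^2)\le1\},\qquad
 [\ell]_G=\min\{\langle\ell,x\rangle\mid G(x)\ge1\},
\]
and define $\rho\in\bZ^p$ by $\rho_i=q-p+2i-1$.

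\begin{theorem}\label{th:matrix}
For every $k\ge1$, one has
\begin{equation}\label{eq:matrix}
 c_k(X_G)=\max\bigl\{[\ell]_G\bigm|\ell\in\bZ_{>0}^p,\ \langle\rho,\ell\rangle\le k+pq-1\bigr\}
\end{equation}
and
\begin{equation}\label{eq:matrix_weyl}
 \frac{k}{G(\rho)}\le c_k(X_G)\le\frac{k+pq-1}{G(\rho)}.
\end{equation}
\end{theorem}

This applies to the Schatten balls $\{\sum_i\sigma_i^r\le1\}$ for $0<r\le2$, which are convex when $r\ge1$. For the unit ball of the trace norm, one has $[\ell]_G=\pi/\sum_i\ell_i^{-1}$, and hence
\[
 \lim_{k\to\infty}\frac{c_k}{k}=\pi\Bigl(\sum_{i=1}^p\sqrt{q-p+2i-1}\Bigr)^{-2}.
\]

The proof of Theorem \ref{th:main} has three steps:
\begin{enumerate}
\item
The domain $X_\fa$ is a limit of Stein domains bounded by level sets of $\varphi$. The limiting capacities can only increase when $\varphi$ is replaced by a more singular potential.
\item
For a potential of Poincar\'e type on a resolution of $\fa$, a closed Reeb orbit determines a valuation $v$. Its period is close to $v(\fa)$, and its index is at least $2A(v)-n+1$. This gives the upper bound.
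\item
The capacity $c_k$ bounds the area of a holomorphic disc whose jet lies in any prescribed cone of codimension $k-1$. Taking the cone to be a component of a contact locus of $\fa$ gives the lower bound.
\end{enumerate}

The last two steps both use the algebraic origin of $X_\fa$, and we do not settle the Weyl law for arbitrary star-shaped domains.

The closest earlier work on singularities is that of McLean, who related indices of Reeb orbits to discrepancies \cite{McLean_md} and recovered the log canonical threshold of a function from the Floer cohomology of its monodromy \cite{McLean_lct}. A connection of the latter with contact loci was proposed in \cite{BBLN}. The second step is a version of McLean's index computation. Estimates of Maslov indices in local models along a normal crossing divisor were given for monodromies by Seidel \cite{Seidel}, and in higher dimensions by Nohara and Ueda \cite{NU}. These arguments deform the symplectic form so that it admits local torus actions, whereas we use the quasi-coordinates of \cite{Kobayashi}. The third step extends the known relation between tangency conditions and descendants \cite{He,CM,Tonkonog,Siegel,Pereira} to singular conditions on jets. It takes the place of the inscribed ellipsoids which give the lower bound in the toric case.

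Section \ref{sc:contact} collects known facts on contact loci. In Section \ref{sc:domains}, we construct $X_\fa$ and reduce Theorem \ref{th:main} to two propositions. The main work is in Sections \ref{sc:reeb} and \ref{sc:discs}, where these are proved. Theorem \ref{th:matrix} is deduced in Section \ref{sc:matrix}.

\section{Contact loci}\label{sc:contact}

Let $V_m$ be the space of polynomials $g=g_1\zeta+\dots+g_m\zeta^m$ with coefficients in $\bC^n$. The group $\bC^\times$ acts by rescaling $\zeta$, so that $g_j$ has weight $j$. By a \emph{cone} we mean an irreducible closed invariant subvariety of $V_m$. Every cone contains $0$. The irreducible components of
\[
 C_m(\fa)=\{g\in V_m\mid\ord_\zeta(f\circ g)\ge m\text{ for all }f\in\fa\}
\]
are cones. The \emph{contact locus} of all arcs in $\bC^n$ along which $\fa$ has order at least $m\ge1$ has codimension $n+\codim C_m(\fa)$, since such arcs pass through the origin.

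\begin{theorem}[{Ein, Lazarsfeld and Musta\c{t}\u{a} \cite[Theorem 2.1]{ELM}}]\label{th:elm}
For $m\ge1$, one has
\[
 n+\codim C_m(\fa)=\min\{A(v)\mid v(\fa)\ge m\}.
\]
\end{theorem}

We write $M_k$ for the right-hand side of \eqref{eq:main}. It is a positive integer, because the order of vanishing at the origin has log discrepancy $n$. If $v$ computes the log canonical threshold, then its multiples show that
\begin{equation}\label{eq:Mk}
 v(\fa)\left\lfloor\frac{k+n-1}{A(v)}\right\rfloor\le M_k\le\frac{k+n-1}{\lct(\fa)}.
\end{equation}

Let $S^1$ act on $S^{2N+1}\subset\bC^{N+1}$ by the Hopf action or its inverse, and let $e$ be the hyperplane class of $\bP^N$.

\begin{lemma}\label{lm:cone}
If $C\subset V_m$ is a cone of codimension $c$, then the pull-back of $e^c$ to $S^{2N+1}\times_{S^1}(V_m\setminus C)$ vanishes in rational cohomology.
\end{lemma}

\begin{proof}
The equivariant class of $C$ vanishes on the complement of $C$. Up to sign, it is $e^c$ times the multidegree of $C$. A Gr\"obner degeneration takes $C$ to a non-empty union of coordinate subspaces with positive multiplicities, and each of these contributes the product of its normal weights \cite[Section 8.5]{MS}. All weights are positive, so the multidegree is not zero.
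\end{proof}

We also fix a log resolution $\varpi:Y\to\bC^n$ of $\fa\cdot\fm$, where $\fm$ is the maximal ideal of the origin. We take it to be a composition of blow-ups with smooth centers over the origin. Write $E=\varpi^{-1}(0)=\bigcup_iE_i$, and put $a_i=\ord_{E_i}\fa\ge1$ and $A_i=A(\ord_{E_i})$. If a point of $E$ lies on exactly $r$ components, we number them $E_1,\dots,E_r$ and choose coordinates $y$ centered at the point with $E_i=\{y_i=0\}$. Then
\begin{align}
 \varphi&=\sum_{i\le r}a_i\log|y_i|^2+(\text{smooth plurisubharmonic}),\label{eq:local_phi}\\
 dz_1\wedge\dots\wedge dz_n&=(\text{unit})\cdot\prod_{i\le r}y_i^{A_i}\cdot\bigwedge_{i\le r}\frac{dy_i}{y_i}\wedge\bigwedge_{j>r}dy_j.\label{eq:local_vol}
\end{align}
The function $\log|z|^2$ has an expression like \eqref{eq:local_phi}, again with positive coefficients. Non-negative integers $d_1,\dots,d_r$, not all zero, define a monomial valuation $v$ in $y_1,\dots,y_r$. It is divisorial, and
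\begin{equation}\label{eq:monomial}
 v(\fa)=\sum_id_ia_i,\qquad A(v)=\sum_id_iA_i.
\end{equation}

\section{Star-shaped domains}\label{sc:domains}

Set $d^c=\frac{\ii}{4\pi}(\bar\partial-\partial)$, so that the standard Liouville form is $\lambda_0=d^c(\pi|z|^2)$. For a strictly plurisubharmonic function $\psi$, the Liouville field of $d^c\psi$ is $\nabla\psi/4\pi$, where the gradient is taken in the K\"ahler metric $dd^c\psi$.

A compact star-shaped domain is \emph{nice} if its boundary is smooth and transverse to the radial field. We use the following properties of the capacities, which are defined with rational coefficients.

\begin{theorem}[{Gutt and Hutchings \cite[Theorem 1.1]{GH}}]\label{th:gh}
On nice star-shaped domains in $\bC^n$, the numbers $c_k$ are finite, non-decreasing in $k$, monotone under symplectic embeddings, and satisfy $c_k(rX)=r^2c_k(X)$. If the Reeb flow on $\partial X$ is non-degenerate, then $c_k(X)$ is the period of a closed Reeb orbit of Conley--Zehnder index $2k+n-1$.
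\end{theorem}

By monotonicity and scaling, $c_k$ extends to star-shaped domains with continuous positive radial function, and is continuous under uniform convergence of radial functions.

We call a function $\chi$ on a small punctured ball around the origin a \emph{weight} if
\begin{itemize}
\item it is smooth and strictly plurisubharmonic, and tends to $-\infty$ at the origin, and
\item no convex combination of $d\chi$ and $d|z|^2$ vanishes at any point.
\end{itemize}
The function $\varphi$ is a weight. Indeed, near any point of $E$, both $\varphi$ and $\log|z|^2$ have positive derivative along $\re(y_1\partial_{y_1})$ by \eqref{eq:local_phi}.

For a weight $\chi$ and $t\ll0$, the set $W_t=\{\chi\le t\}\cup\{0\}$ is a compact domain with smooth boundary. A \emph{filling} of $W_t$ is a smooth strictly plurisubharmonic function $\psi$ on $W_t$ which equals $\chi$ near the boundary. Fillings form a convex set. By Moser's argument, the forms $dd^c\psi$ are therefore related by diffeomorphisms which are the identity near $\partial W_t$.

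A \emph{standard filling} is a regularized maximum \cite[Lemma I.5.18]{Demailly} of $\chi$ and $\delta\pi|z|^2+t-1$, for small $\delta>0$. By the second condition on weights, its only critical point is the origin. Hence every backward Liouville trajectory converges to the origin. Near the origin, the map $z\mapsto\sqrt\delta z$ pulls $\lambda_0$ back to $d^c\psi$. It extends uniquely along the Liouville flows to an embedding
\begin{equation}\label{eq:Theta}
 \Theta_\psi:W_t\to\bC^n,\qquad\Theta_\psi^*\lambda_0=d^c\psi,
\end{equation}
whose image is a nice star-shaped domain. So $c_k(W_t)$ is defined, and does not depend on the filling. It is non-decreasing in $t$, and we put
\[
 c_k(\chi)=\lim_{t\to-\infty}c_k(W_t).
\]

The next lemma glues potentials to produce an embedding, as in \cite{WN}.

\begin{lemma}\label{lm:compare}
If $\chi$ and $\chi'$ are weights and $\chi'-\chi\to-\infty$ at the origin, then $c_k(\chi)\le c_k(\chi')$.
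\end{lemma}

\begin{proof}
Let $W'$ be a small sublevel set of $\chi'$. For a large constant $K$, the regularized maximum of $\chi'$ and $\chi-K$ equals $\chi'$ near $\partial W'$. It equals $\chi-K$ near $W_t$ for $t\ll0$. Replacing it on $W_t$ by $\psi-K$, where $\psi$ is a filling of $W_t$, we get a filling of $W'$ for which the inclusion of $W_t$ is symplectic.
\end{proof}

Now take $\chi=\varphi$, and fix $t$ and a standard filling $\psi$. The germ of $\Theta_\psi$ along $\partial W_t$ extends along the Liouville flow of $d^c\varphi$ to an embedding
\[
 \Theta_\varphi:W_t\setminus\{0\}\to\bC^n,\qquad\Theta_\varphi^*\lambda_0=d^c\varphi.
\]
For $s\le t$, let $X_s$ be the nice star-shaped domain bounded by $\Theta_\varphi(\partial W_s)$. We define
\[
 X_\fa=\bigcap_{s\le t}X_s.
\]
Theorem \ref{th:main} holds for any choice of the generators, of $t$, and of $\psi$.

\begin{lemma}\label{lm:domain}
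The set $X_\fa$ is star-shaped with continuous positive radial function, and $c_k(X_\fa)=c_k(\varphi)$.
\end{lemma}

\begin{proof}
By \eqref{eq:local_phi}, the form $dd^c\varphi$ extends smoothly to $Y$. At a point close to $E$, choose $i\le r$ with $|y_i|$ minimal. The field $\re(y_i\partial_{y_i})$ has length $O(|y_i|)$, and the derivative of $\varphi$ along it is bounded below by a positive constant. Since $E$ is compact, it follows that $|\nabla\varphi|^2\ge ce^{-\beta\varphi}$ near the origin, for some $c,\beta>0$. The backward Liouville flow thus takes $\partial W_s$ to the origin in time $O(e^{\beta s})$. Hence the radial functions of $X_s$ converge uniformly to a positive function.

It remains to see that $X_s$ is symplectomorphic to $W_s$. Extend a standard filling of $W_s$ by $\varphi$ to a filling $\psi'$ of $W_t$, and construct $\Theta_{\psi'}$ as in \eqref{eq:Theta}. On the shell between $\partial X_s$ and $\partial X_t$, the map $\Theta_{\psi'}\circ\Theta_\varphi^{-1}$ preserves $\lambda_0$. It therefore extends to a symplectomorphism $h$ of $\bC^n\setminus\{0\}$ which commutes with dilations. Moser's argument for $\psi$ and $\psi'$ gives a symplectomorphism of $\bC^n$ which equals $h$ outside $X_t$. After conjugation by a dilation, it equals $h$ outside a small ball in $X_s$, and then it carries $X_s$ onto $\Theta_{\psi'}(W_s)$.
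\end{proof}

The following two statements are established in Sections \ref{sc:reeb} and \ref{sc:discs}.

\begin{proposition}\label{pr:upper}
One has $c_k(\varphi)\le M_k$.
\end{proposition}

\begin{proposition}\label{pr:discs}
Let $W$ be a small sublevel set of a weight, with a standard filling $\psi$. Let $C\subset V_m$ be a cone of codimension $k-1$, and let $L>c_k(W)$. Then there are a bounded domain $D\subset\bC$ containing $0$ and a proper holomorphic map $g:D\to\operatorname{int}W$ such that $g(0)=0$, the $m$-jet of $g$ at $0$ lies in $C$, and
\[
 \int_Dg^*dd^c\psi\le L.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $m=M_k$. By Theorem \ref{th:elm}, the set $C_m(\fa)$ has a component $C$ of codimension $k'-1$ with $k'\le k$. Take $t\ll0$ and $L>c_k(W_t)\ge c_{k'}(W_t)$, and let $g$ be given by Proposition \ref{pr:discs}. Every $f_j\circ g$ vanishes to order at least $m$ at $0$. The positive measure $dd^c(\varphi\circ g)$ therefore has mass at least $m$ at that point.

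Choose a regular value $s<t$ of $\psi\circ g$ close to $t$. The set $D_s=\{\psi\circ g\le s\}$ is compact, and $\psi\circ g=\varphi\circ g$ near its boundary. Stokes' theorem gives
\[
 L\ge\int_{D_s}g^*dd^c\psi=\int_{\partial D_s}d^c(\varphi\circ g)=\int_{D_s}dd^c(\varphi\circ g)\ge m.
\]
Hence $c_k(\varphi)\ge M_k$. Together with Proposition \ref{pr:upper} and Lemma \ref{lm:domain}, this proves \eqref{eq:main}. Then \eqref{eq:weyl} follows from \eqref{eq:Mk}.
\end{proof}

\section{Indices of Reeb orbits}\label{sc:reeb}

We now prove Proposition \ref{pr:upper}. Choose positive integers $a_i'$ such that $-\sum_ia_i'E_i$ is $\varpi$-ample. Let $s_i$ be the canonical section of $\mathcal O(E_i)$, and put $x_i=-\log\|s_i\|^2$. The forms $dd^cx_i$ on $Y\setminus E$ extend smoothly to $Y$. We choose the Hermitian metrics so that
\[
 \omega_Y=-\sum_ia_i'\,dd^cx_i
\]
is K\"ahler on a compact neighborhood of $E$. After rescaling the metrics, the $x_i$ are as large as we like on this neighborhood. Since
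\[
 dd^c(-\log x_i)=\frac{dx_i\wedge d^cx_i}{x_i^2}-\frac{dd^cx_i}{x_i},
\]
we may assume that
\begin{equation}\label{eq:positive}
 \omega_Y+\sum_{i\in I}dd^c(-\log x_i)\ge\tfrac12\omega_Y
\end{equation}
for every set $I$ of indices. Fix $\epsilon>0$, and put
\[
 \Phi=\varphi-\epsilon\sum_i(a_i'x_i+\log x_i),\qquad b_i=a_i+\epsilon a_i'.
\]
In the coordinates of Section \ref{sc:contact}, one has
\begin{equation}\label{eq:local_Phi}
 \Phi=\sum_{i\le r}b_i\log|y_i|^2-\epsilon\sum_{i\le r}\log x_i+h,
\end{equation}
where $h$ is smooth, and is strictly plurisubharmonic by \eqref{eq:positive}. The derivative of $\Phi$ along $\re(y_1\partial_{y_1})$ is positive near $y=0$, so $\Phi$ is a weight. Lemma \ref{lm:compare} gives
\begin{equation}\label{eq:compare}
 c_k(\varphi)\le c_k(\Phi).
\end{equation}
The Reeb fields of $d^c\Phi$ on the level sets of $\Phi$ form the vector field
\[
 R=\frac{4\pi J\nabla\Phi}{|\nabla\Phi|^2},
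\]
where $J$ is the complex structure.

Consider a sequence of points $p_\nu\in Y\setminus E$ converging to a point of $E$, and take coordinates $y$ at the limit. For $i\le r$, put $\ell_i=-\log|y_i(p_\nu)|^2$, and let $\ell=\max_i\ell_i$. These numbers depend on $\nu$ and tend to infinity. After passing to a subsequence, $\ell_i/\ell$ converges to some $\mu_i\in[0,1]$, with $\max_i\mu_i=1$. On a fixed small polydisc $\Delta$ of radius less than $1/4$, define a local biholomorphism to $Y\setminus E$ by
\begin{equation}\label{eq:chart}
 y_i=y_i(p_\nu)e^{\ell_iw_i}\quad(i\le r),\qquad y_j=y_j(p_\nu)+w_j\quad(j>r).
\end{equation}

\begin{lemma}\label{lm:model}
After pulling back by \eqref{eq:chart}, the following hold in $C^\infty(\Delta)$ as $\nu\to\infty$.
\begin{enumerate}
\item The forms $dd^c\Phi$ converge to a K\"ahler form.
\item The functions $(\Phi-\Phi(p_\nu))/\ell$ converge to $2\sum_{i\le r}b_i\mu_i\re w_i$.
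\item The fields $\ell R$ converge to a field $R_\infty$, which satisfies
\[
 dw_i(R_\infty)|_{w=0}=\frac{2\pi\ii\,b_i\mu_i}{\sum_jb_j^2\mu_j^2}\qquad(i\le r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\le r$, one has $|y_i|\le e^{-\ell_i/4}$ on $\Delta$, and each differentiation multiplies $y_i$ by $\ell_i$. So $y_i\to0$ in $C^\infty$. Any smooth function of $y$ therefore converges in $C^\infty$ to its value at $(0,\dots,0,w_{r+1},\dots,w_n)$. Since $x_i+\log|y_i|^2$ is smooth, it also follows that $x_i/\ell_i\to1-2\re w_i$. By \eqref{eq:local_Phi},
\[
 \Phi=\text{constant}+2\sum_{i\le r}b_i\ell_i\re w_i+\Phi_\nu,
\]
where
\[
 \Phi_\nu\to-\epsilon\sum_{i\le r}\log(1-2\re w_i)+h(0,\dots,0,w_{r+1},\dots,w_n).
\]
This proves the first two claims, and the convergence of $\ell R$ follows from them. The limit metric is a product, whose first $r$ factors are equal. Hence at $w=0$ the numbers $dw_i(R_\infty)$ are a common positive multiple of $\ii\,b_i\mu_i$. The multiple is determined by $d^c\Phi(R)=1$.
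\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:upper}]
Take $t_\nu\to-\infty$, and let $T_\nu$ be the $k$-th capacity of $\{\Phi\le t_\nu\}$, so that $T_\nu\to T=c_k(\Phi)$. For each $\nu$, apply Theorem \ref{th:gh} to a sequence of non-degenerate perturbations of this star-shaped domain which tend to it in $C^\infty$. The Arzel\`a--Ascoli theorem gives a closed orbit $\gamma_\nu$ of $R$ on $\{\Phi=t_\nu\}$ of period $T_\nu$, which is a limit of non-degenerate orbits $\gamma'$ of the perturbed flows with
\begin{equation}\label{eq:index}
 \CZ(\gamma')=2k+n-1.
\end{equation}

Pass to a subsequence, and apply Lemma \ref{lm:model} to $p_\nu=\gamma_\nu(0)$. The field $R$ is $O(1/\ell)$ in $C^1(\Delta)$, and the periods are bounded. So $\gamma_\nu$ lifts to a path $w:[0,T_\nu]\to\Delta$ which starts at $0$ and stays within $O(1/\ell)$ of it. As $\gamma_\nu$ is closed, one has $\ell_iw_i(T_\nu)=2\pi\ii\,d_i$, where $d_i\in\bZ$ is its winding number around $E_i$. The third part of Lemma \ref{lm:model} gives
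\[
 d_i=\frac{Tb_i\mu_i^2}{\sum_jb_j^2\mu_j^2}+o(1).
\]
Thus the $d_i$ are eventually constant and non-negative, and
\begin{equation}\label{eq:period}
 T=\sum_id_ib_i.
\end{equation}
There is nothing to prove if $T=0$. Otherwise the $d_i$ define a valuation $v$ as in \eqref{eq:monomial}.

The frame $\partial_{w_1},\dots,\partial_{w_n}$ is single-valued along $\gamma_\nu$, since $\partial_{w_i}=\ell_iy_i\partial_{y_i}$ for $i\le r$. In this frame, the metric, the vector $\ell R$ and the contact hyperplane $\xi=\ker\partial\Phi$ converge to constants, uniformly along $\gamma_\nu$. Project a fixed basis of the limit hyperplane to $\xi$ and orthonormalize it. This gives a unitary trivialization $\tau$ of $\xi$ along $\gamma_\nu$ which is almost constant in the frame.

The derivative of the flow of $R$ for time at most $T_\nu$ is $\mathrm{id}+O(1/\ell)$ in the coordinates $w$. For large $\nu$, the linearized Reeb flow in the trivialization $\tau$ is therefore a path in a small neighborhood of the identity in $\mathrm{Sp}(2n-2)$. The same holds for $\gamma'$ once the perturbation is small enough. Such a path is homotopic, with fixed endpoints, to the flow of a small quadratic Hamiltonian. Its index is half the signature of that Hamiltonian, so
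\[
 |\CZ_\tau(\gamma')|\le n-1.
\]

One has $T\bC^n=\bC R\oplus\xi$ along the level set. Hence $\CZ(\gamma')-\CZ_\tau(\gamma')$ is twice the winding number of $(dz_1\wedge\dots\wedge dz_n)(R,\tau)$. By \eqref{eq:local_vol}, this form is a unit times $\prod_iy_i^{A_i}$ times a constant multiple of $dw_1\wedge\dots\wedge dw_n$. The winding number is thus $\sum_id_iA_i=A(v)$. Now \eqref{eq:index} gives
\[
 2k+n-1\ge2A(v)-(n-1),
\]
that is, $A(v)\le k+n-1$. By \eqref{eq:compare} and \eqref{eq:period},
\[
 c_k(\varphi)\le T\le\Bigl(1+\epsilon\max_i\frac{a_i'}{a_i}\Bigr)v(\fa)\le\Bigl(1+\epsilon\max_i\frac{a_i'}{a_i}\Bigr)M_k.
\]
Letting $\epsilon\to0$ finishes the proof.
\end{proof}

\section{Holomorphic discs with prescribed jets}\label{sc:discs}

Let $W$, $\psi$, $C$ and $L$ be as in Proposition \ref{pr:discs}. Let $(\widehat W,\lambda)$ be the completion of $(W,d^c\psi)$, with radial coordinate $r$ equal to $1$ on $\partial W$. Choose $L'\in(c_k(W),L)$ which is not the period of a Reeb orbit. Take a smooth function $H$ which vanishes on $W$, and which on $\{r>1\}$ is a convex function of $r$ with positive derivative and eventual slope $L'$. If this slope is reached close enough to $r=1$, then every $1$-periodic orbit $\gamma$ of $H$ has action $\int_\gamma\lambda-\int H(\gamma)<L$. Let $J$ be a compatible almost complex structure which is the given one on $W$ and is cylindrical at infinity.

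We recall the equivariant Floer complex from \cite{BO} and \cite[Section 5]{GH}. The function $\sum_jj|\eta_j|^2$ on $S^{2N+1}$ has critical circles $Z_0,\dots,Z_N$. Floer data $(H_\nu,J_\nu)$ depend on $(\theta,\eta)\in\bR/\bZ\times S^{2N+1}$, and are invariant under the diagonal circle action. A generator is a circle of pairs, each consisting of a critical point $\eta$ and a $1$-periodic orbit of the corresponding Hamiltonian. The differential counts, modulo $\bR\times S^1$, pairs $(\eta,u)$ in which $\eta:\bR\to S^{2N+1}$ is an upward gradient line and
\begin{equation}\label{eq:floer}
 \partial_su+J_{\nu,\theta,\eta(s)}\bigl(\partial_\theta u-X_{H_{\nu,\theta,\eta(s)}}\bigr)=0.
\end{equation}
We place the input at $s=+\infty$ and the output at $s=-\infty$.

Fix a closed ball $B$ around the origin on which $\psi$ is quadratic. We choose regular admissible data of slope $L'$, converging to $(H,J)$ in $C^\infty$ as $\nu\to\infty$, such that
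\begin{itemize}
\item on $W$, the Hamiltonian vector field is that of $\epsilon_\nu\psi$, where $0<\epsilon_\nu<1$ and $\epsilon_\nu\to0$,
\item the origin is the only constant orbit, and all other orbits lie outside $W$, and
\item $J_\nu=J$ on $B$.
\end{itemize}
The last condition does not obstruct transversality. A trajectory asymptotic to a non-constant orbit leaves $B$, and the linearized operator at $u\equiv0$ is invertible.

The constant generators $o_j=(Z_j,0)$ span a subcomplex with homology $H_*(W,\partial W)\otimes H_*(\bP^N)$. By the definition of $c_k$ in \cite[Section 4]{GH}, the inequality $c_k(W)<L'$ implies that $o_{k-1}$ is a boundary if $N$ is large. We fix such an $N$, which works for all $\nu$ by continuation. Thus
\begin{equation}\label{eq:killed}
 \partial x=o_{k-1}
\end{equation}
for a rational combination $x$ of non-constant generators of degree $\deg o_{k-1}+1$.

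On $B$, equation \eqref{eq:floer} reads $\partial_su+\ii\,\partial_\theta u+2\pi\epsilon_\nu u=0$. A solution which tends to the origin as $s\to-\infty$ therefore has the form
\begin{equation}\label{eq:end}
 u(s,\theta)=e^{-2\pi\epsilon_\nu s}g(\zeta),\qquad\zeta=e^{2\pi(s+\ii\theta)},
\end{equation}
for $s\ll0$, where $g=\sum_{j\ge1}g_j\zeta^j$ is holomorphic. Let $\jet(u)\in V_m$ be the $m$-jet of $g$. Rotation in $\theta$ acts on it through $S^1\subset\bC^\times$. Translation of $s$ by $\sigma$ acts by
\begin{equation}\label{eq:translation}
 g_j\mapsto e^{2\pi(j-\epsilon_\nu)\sigma}g_j.
\end{equation}

\begin{lemma}\label{lm:trajectory}
For every $\nu$, there is a solution $(\eta,u)$ whose input is a non-constant generator, such that $u\to0$ as $s\to-\infty$, $\jet(u)\in C$, and $|\jet(u)|\in\{0,1\}$.
\end{lemma}

\begin{proof}
For a non-constant generator $y$, let $\cM(y)$ be the space of solutions with input $y$ and with $u\to0$ as $s\to-\infty$, modulo $\bR\times S^1$. We impose no condition on $\eta(-\infty)$. Near a given solution, the equation does not involve $\eta(s)$ for $s\ll0$, because the data on $B$ are independent of $\eta$. So $\cM(y)$ is cut out by a smooth Fredholm problem parametrized by the stable manifold of a critical circle. By regularity it is a manifold, of dimension $\deg y-\deg o_0-1$. The trajectories from $y$ to $o_j$ form the transversely cut out locus
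\begin{equation}\label{eq:stratum}
 \eta_0=\dots=\eta_{j-1}=0,\qquad\eta_j\ne0.
\end{equation}
We give $\cM(y)$ its coherent orientation. This induces the usual orientation on \eqref{eq:stratum}, up to a sign which is independent of $y$.

A sequence in $\cM(y)$ without a convergent subsequence breaks into trajectories between non-constant generators, followed by an element of some $\cM(y')$. Breaking at constant generators causes no loss of compactness, since $u\equiv0$ on all later components.

Suppose that the lemma is false. Then $\jet(u)$ never vanishes, and by \eqref{eq:translation} each $\bR$-orbit has a unique representative with $|\jet(u)|=1$. Using this representative, define
\[
 \ev:\cM(y)\to U=S^{2N+1}\times_{S^1}(V_m\setminus C),\qquad[\eta,u]\mapsto[\eta(0),\jet(u)].
\]
This map is smooth, because $\jet(u)$ is read off from finitely many Fourier coefficients of $u(s,\cdot)$ for $s\ll0$. If a sequence breaks, then suitable translates converge to the component in $\cM(y')$, uniformly near $s=-\infty$. Their jets converge to the jet of that component, which is not zero. Hence $\ev$ extends continuously to the compactification, by evaluation on $\cM(y')$.

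The closed submanifold $P=\{\eta_0=\dots=\eta_{k-2}=0\}$ of $U$ is Poincar\'e dual to $\pm e^{k-1}$. By Lemma \ref{lm:cone}, it bounds a locally finite smooth rational chain $Q$, of codimension $2k-3$. When $\dim\cM(y)=2k-2$, the description \eqref{eq:stratum} gives
\[
 \#\ev^{-1}(P)=\pm\langle\partial y,o_{k-1}\rangle.
\]
The moduli spaces of smaller dimension miss $P$. We may therefore move $P$ and $Q$ by a small isotopy, without changing these numbers, so that $Q$ is transverse to the finitely many evaluation maps.

For $\dim\cM(y')=2k-3$, put $\kappa(y')=\#\ev^{-1}(Q)$. This is finite, since moduli spaces of smaller dimension miss $Q$. For $\dim\cM(y)=2k-2$, the preimage of $Q$ is a one-dimensional chain. Its boundary is $\ev^{-1}(P)$, and its ends correspond by gluing to rigid trajectories from $y$ to some $y'$, followed by a point counted in $\kappa(y')$. It follows that
\[
 \langle\partial y,o_{k-1}\rangle=\pm\sum_{y'}\langle\partial y,y'\rangle\,\kappa(y'),
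\]
where the sum is over non-constant generators and the sign does not depend on $y$. Apply this linear identity to the chain $x$. By \eqref{eq:killed}, the left-hand side is $1$ and the right-hand side is $0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:discs}]
Take solutions from Lemma \ref{lm:trajectory}, and denote their jets by $j_\nu\in C$. Translate each of them by a number $\sigma_\nu$, so that the resulting map $u_\nu$ sends $\{s\le0\}$ into $B$ and meets $\partial B$ at $s=0$. The functions $g^\nu$ given by \eqref{eq:end} are then uniformly bounded on the unit disc. A subsequence converges there to a holomorphic map $g$ with $g(0)=0$.

We claim that the $m$-jet of $g$ lies in $C$. If $j_\nu=0$ for infinitely many $\nu$, this jet is zero. Otherwise we may assume that $j_\nu$ converges to a unit vector $j\in C$. The Cauchy estimates and \eqref{eq:translation} show that $\sigma_\nu$ is bounded above. If a subsequence of $\sigma_\nu$ tends to $-\infty$, the jet of $g$ is again zero. If a subsequence tends to $\sigma\in\bR$, then $\epsilon_\nu\sigma_\nu\to0$, and the jet is the image of $j$ under $e^{2\pi\sigma}\in\bC^\times$. In each case it belongs to $C$.

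The maps $u_\nu$ stay in a fixed compact set by the maximum principle. Their energies are less than $L$ for large $\nu$, since $H_\nu\to H$. Exactness excludes bubbling. A subsequence therefore converges in $C^\infty_{\mathrm{loc}}$ to a solution $u$ of the Floer equation for $(H,J)$, of energy at most $L$. It equals $g(\zeta)$ for $s<0$, so it extends over the $\zeta$-plane with $u(0)=0$. It is not constant, since it meets $\partial B$.

As the energy is finite, there are $s_i\to\infty$ such that $u(s_i,\cdot)$ converges to a $1$-periodic orbit of $H$. The action of this orbit is the energy of $u$, which is positive. So the orbit is not constant, and it lies outside $W$. The component $D$ of $u^{-1}(\operatorname{int}W)$ containing $0$ is therefore bounded, and $u:D\to\operatorname{int}W$ is proper. Since $H$ vanishes on $W$, this map is holomorphic and its area is at most the energy of $u$.
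\end{proof}

\section{Domains of matrices}\label{sc:matrix}

We prove Theorem \ref{th:matrix}. The case $pq=1$ is that of a disc, so assume $n=pq\ge2$.

For a large integer $N$, let $\Lambda$ be the set of $a\in\bZ_{\ge0}^p$ with $N\le G(a)\le2N$. Let $G_\Lambda$ be the homogeneous concave function with
\[
 \{G_\Lambda\ge1\}=\conv\Lambda+\bR_{\ge0}^p.
\]
Then $NG_\Lambda\le G$. Rounding coordinates down, and using the uniform continuity of $G$ on compact sets, shows that $NG_\Lambda/G\to1$ uniformly. Both sides of \eqref{eq:matrix} are monotone and homogeneous in $G$. It is therefore enough to prove \eqref{eq:matrix} for $G=G_\Lambda$.

For each partition $\mu\in\Lambda$, apply the Schur functor $S^\mu$ to $Z$, and write the resulting linear map in orthonormal bases. Let $\fa$ be generated by all the matrix entries so obtained. If $x=(\sigma_1^2,\dots,\sigma_p^2)$, then the sum of their squared absolute values is a sum of Schur polynomials,
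\[
 \sum_\mu\tr S^\mu(ZZ^*)=\sum_\mu s_\mu(x)=\sum_a\kappa_ax^a.
\]
The coefficients $\kappa_a$ are positive integers. The exponents lie in $\conv\Lambda$ and include every element of $\Lambda$. As $\Lambda$ meets each coordinate axis, the zero set of $\fa$ is the origin.

The map used in the next proof is of the kind that appears in the symplectic duality of \cite{DL}.

\begin{lemma}\label{lm:matrix}
One has $X_\fa=X_G$.
\end{lemma}

\begin{proof}
Let $\chi$ be either $\varphi$ or a standard filling. Then $\chi(Z)=F(ZZ^*)$ for a smooth conjugation-invariant function $F$ of Hermitian matrices. The gradient $\nabla F(ZZ^*)$ commutes with $ZZ^*$, and its eigenvalues $\partial F/\partial x_i$ are positive. Let $S$ be its positive square root, and put $\Theta(Z)=\pi^{-1/2}SZ$. Then
\[
 \Theta^*\lambda_0=\frac1{2\pi}\im\bigl(\tr(S^2\,dZ\,Z^*)+\tr(dS\cdot ZZ^*S)\bigr)=d^c\chi,
\]
because the second trace is that of a product of two Hermitian matrices. For the filling, $\Theta$ equals $\sqrt\delta Z$ near the origin. A map which preserves Liouville forms intertwines their flows, so these are the maps $\Theta_\psi$ and $\Theta_\varphi$ of Section \ref{sc:domains}.

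For $\chi=\varphi$, the numbers $\pi\sigma_i(\Theta(Z))^2=x_i\,\partial F/\partial x_i$ are the coordinates of
\[
 \mathbf m=\sum_aP_a\,a+x,\qquad P_a=\frac{\kappa_ax^a}{\sum_b\kappa_bx^b}.
\]
Hence $G(\mathbf m)\ge1$. Suppose that $0<x_i<1$ for all $i$, and put $\xi_i=-\log x_i$. Since $[\xi]_G=\min_a\langle a,\xi\rangle$, one has
\[
 P_a\le\kappa_ae^{-(\langle a,\xi\rangle-[\xi]_G)}.
\]
The function $se^{-s}$ is bounded for $s\ge0$, so
\[
 G(\mathbf m)\,[\xi]_G\le\langle\mathbf m,\xi\rangle\le[\xi]_G+O(1).
\]
As $Z\to0$, one has $[\xi]_G\to\infty$, and thus $G(\mathbf m)\to1$. By continuity, this also holds through matrices of lower rank. The domains $X_s$ therefore decrease to $X_G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:matrix}]
The group $\mathrm{GL}_p(\bC[\![\zeta]\!])\times\mathrm{GL}_q(\bC[\![\zeta]\!])$ acts on arcs in $\bC^{p\times q}$, and preserves the order of $\fa$. Each orbit contains a diagonal arc with entries $\zeta^{\ell_i}$, where $\infty\ge\ell_1\ge\dots\ge\ell_p\ge0$. Docampo \cite[Section 5]{Docampo} showed that for finite $\ell$ this orbit has codimension $\langle\rho,\ell\rangle$. The order of $\fa$ along it is
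\[
 \min_{a\in\Lambda}\langle a,\ell\rangle=[\ell]_G,
\]
which is positive exactly when all $\ell_i$ are positive.

Replacing each $\ell_i$ by $\min(\ell_i,m)$ does not affect whether the order is at least $m$. So the $m$-th contact locus is a finite union of closures of orbits with finite $\ell$, and its codimension is
\[
 \min\{\langle\rho,\ell\rangle\mid[\ell]_G\ge m\}.
\]
Theorems \ref{th:main} and \ref{th:elm} and Lemma \ref{lm:matrix} now give \eqref{eq:matrix}. The ordering of the $\ell_i$ may be dropped, since $[\ell]_G$ is symmetric and the decreasing order minimizes $\langle\rho,\ell\rangle$.

Finally, let $G$ be arbitrary. The upper bound in \eqref{eq:matrix_weyl} follows from $G(\rho)[\ell]_G\le\langle\rho,\ell\rangle$. For the lower bound, a supporting hyperplane of $G$ at $\rho$ gives $\ell^*\in\bR_{\ge0}^p$ with $\langle\rho,\ell^*\rangle=1$ and $[\ell^*]_G=1/G(\rho)$. Put $\ell_i=\max(1,\lceil k\ell_i^*\rceil)$. Then $[\ell]_G\ge k/G(\rho)$, and the integer $\langle\rho,\ell\rangle$ is strictly less than $k+\sum_i\rho_i=k+pq$.
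\end{proof}

\begin{remark}
For an ideal generated by monomials, the computation in Lemma \ref{lm:matrix} identifies $X_\fa$ with the toric domain lying under the Newton polyhedron. Its contact loci are unions of coordinate subspaces, and \eqref{eq:main} becomes the formula of \cite[Theorem 1.14]{GH}. For a general ideal, Theorems \ref{th:main} and \ref{th:elm} give
\[
 \codim C_m(\fa)=\#\{k\mid c_k(X_\fa)<m\}.
\]
The capacities of $X_\fa$ and the codimensions of the contact loci of $\fa$ thus determine each other.
\end{remark}

\end{document}
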